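# Asymptotic stability of stratified fluids in closed containers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional viscous Boussinesq system without density diffusion in an arbitrary smooth bounded domain with no-slip walls. First, we show that arbitrarily small, smooth, compactly supported perturbations of any hydrostatic equilibrium can produce unbounded density gradients. Second, we prove that every smooth, uniformly decreasing stratification is asymptotically stable under the small perturbations that an incompressible motion can create. The density converges in $C^1$, the excess energy is $O(t^{-2})$, and every fluid particle returns to its original position. No condition on the shape of the container is needed. In a uniformly convex container, the two results give a dichotomy for all small smooth solutions.

The proof combines energy estimates for time-dependent vector fields, adapted to the boundary layers at the walls, with a decay estimate for a potential of the displacement.

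## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded connected open set with smooth boundary. We consider the Boussinesq system, with gravity and viscosity normalized to one,
$$
\rho_t+u\cdot\nabla\rho=0,\qquad u_t+u\cdot\nabla u+\nabla p=\Delta u-\rho e_2,\qquad \nabla\cdot u=0, \tag{1.1}
$$
together with
$$
u=0\ \text{ on }\partial\Omega,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0). \tag{1.2}
$$
Each profile $\rho_s(x_2)$ defines a hydrostatic equilibrium $(\rho_s,0)$. We take $\rho_s$ smooth on $\mathbb R$ with bounded derivatives, and call it stable if
$$
N^2:=-\rho_s'\ge\gamma>0. \tag{1.3}
$$
The question of this paper is whether a stably stratified fluid in a closed vessel returns to equilibrium after a small disturbance.

### 1.1. Background

For smooth $\rho_0$ and divergence-free $u_0\in H^2\cap H_0^1$, the problem has a unique global strong solution, with $u\in L^1_{\rm loc}([0,\infty);W^{1,\infty})$ [2]. If the data are smooth and satisfy the usual compatibility conditions, this solution belongs to $C^\infty([0,\infty)\times\overline\Omega)$ [1]. We then call it a *smooth solution*.

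Doering, Wu, Zhao and Zheng [7] raised the problem of the long-time behavior in bounded domains. Their simulations in a box suggest that the density converges to a stable stratification. The velocity is known to decay [7, 12, 2, 4]. Strong convergence of the density has been obtained in these domains only under additional hypotheses on the solution [1, 4].

To our knowledge, all unconditional stability theorems with strong convergence of the density concern flat, horizontally invariant geometries. See [5, 9] for damped and stress-free models, and [16] for a conditional result on the torus. The closest results are those in the no-slip periodic channel: Dalibard, Guillod and Leblond [6] and Park [15] treated the Stokes transport system, and Park [14] treated (1.1). Park's theorem gives $L^2$ convergence at rate $t^{-1}$ for small perturbations in $H_0^2\cap H^4$. Growth of Sobolev norms caused by topological obstructions was established in [10, 14], following [11].

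### 1.2. Some observations on side walls

In the channel, $\partial_1$ is tangent to the boundary and commutes with the equations. In a container it has neither property, and two new effects appear.

The first is that the level curves of $\rho$ end on the wall, where (1.2) pins them. The wall values determine the only possible continuous limit, and this limit must also be equimeasurable with $\rho_0$. The two requirements generally conflict.

The second is the formation of boundary layers. Neglecting inertia, the linearized equation for the potential $\zeta$ of the displacement is
$$
\Delta^2\zeta_t=\partial_1(N^2\partial_1\zeta).
$$
At time $t$, a structure of horizontal length $\ell$ survives only if its thickness is at most about $t^{-1/4}\ell^{1/2}$. Layers of thickness $t^{-1/2}$ form along sloping walls, and their scale changes near every horizontal tangent. The nonlinearity could turn these layers into thin, horizontally long structures, which relax very slowly.

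We show that this does not happen. Where $\ell$ is large, the solution is regular enough for a direct estimate. Where $\ell$ is small, the wall is close in the horizontal direction, and Hardy's inequality compensates for the loss of regularity.

### 1.3. Main results

The first result makes the obstruction precise.

**Theorem 1.1.** *Let $\rho_s$ be any smooth profile, and let $(\rho,u)$ be a strong solution with $\rho_0\in C^\infty(\overline\Omega)$ and $\rho_0=\rho_s$ on $\partial\Omega$. If $\rho_0$ is not equimeasurable with $\rho_s$, then $\sup_t\|\nabla\rho(t)\|_{L^\infty}=\infty$. If $\int_\Omega\rho_0\neq\int_\Omega\rho_s$, then*
$$
\limsup_{t\to\infty}t^{-1/6}\|\partial_1\rho(t)\|_{L^2}=\infty .
$$

This applies to $u_0=0$ and $\rho_0=\rho_s+\epsilon\varphi$, for every nonzero $0\le\varphi\in C_c^\infty(\Omega)$ and every $\epsilon>0$. So the stability theorem of [14] is false in every container, at every level of regularity.

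The natural perturbations are instead those obtained by moving the fluid. Our main theorem concerns these. We write $X_t$ for the flow map of $u$, normalized to be the identity at time zero.

**Theorem 1.2.** *For each $\sigma\in(0,1/8)$ there is an integer $K$ with the following property. If $\rho_s$ satisfies (1.3), there are $\epsilon_0,C>0$, depending only on $\Omega,\sigma,\gamma$ and $\|\rho_s'\|_{C^K}$, such that the following holds. Let $(\rho,u)$ be a smooth solution with $\rho_0=\rho_s\circ Y^{-1}$, where $Y$ is a smooth area-preserving diffeomorphism of $\overline\Omega$ that fixes $\partial\Omega$ pointwise. Suppose that*
$$
\|Y-\mathrm{id}\|_{C^K}+\|u_0\|_{C^K}\le\epsilon\le\epsilon_0 .
$$
*Then for all $t\ge0$,*
$$
\|\rho(t)-\rho_s\|_{L^2}^2+\|u(t)\|_{L^2}^2+\int_\Omega(\rho(t)-\rho_s)x_2\,dx\le \frac{C\epsilon^2}{(1+t)^2}, \tag{1.4}
$$
$$
\|\rho(t)-\rho_s\|_{C^1}+(1+t)\|u(t)\|_{C^1}+\|X_t\circ Y-\mathrm{id}\|_{C^1}\le \frac{C\epsilon}{(1+t)^{1/8-\sigma}}. \tag{1.5}
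$$

The domain may have holes, overhangs, flat pieces, and horizontal tangencies of any order. The last term in (1.5) says that the fluid undoes its horizontal as well as its vertical displacement. Data of the required form arise, for example, when the equilibrium is stirred for a finite time by a small smooth force.

Let $\rho_0^*(x_2)$ denote the nonincreasing profile equimeasurable with $\rho_0$.

**Corollary 1.3.** *Suppose $\partial\Omega$ has positive curvature and $\rho_s$ satisfies (1.3). Given $\sigma\in(0,1/8)$, there are $K'$ and $\epsilon_1>0$ such that every smooth solution with $\|\rho_0-\rho_s\|_{C^{K'}}+\|u_0\|_{C^{K'}}\le\epsilon\le\epsilon_1$ satisfies the following dichotomy.*

1. *If $\rho_0=\rho_0^*$ on $\partial\Omega$, then (1.4) and (1.5) hold with $\rho_0^*$ in place of $\rho_s$ and a suitable $Y$.*
2. *Otherwise, $\sup_t\|\nabla\rho(t)\|_{L^\infty}=\infty$.*

**Remark 1.4.** The energy rate in (1.4) is the one proved in the channel in [14], where it is compared with the box simulations of [7]. We require much more regularity than [14], we do not treat corners, and we do not claim that the exponents $1/6$ and $1/8$ are sharp. We also do not describe the limit in the second case of Corollary 1.3.

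**Remark 1.5.** Several tools come from earlier work. Theorem 1.1 follows the interpolation strategy of [11, 10, 14]. Conormal vector fields are used as in [13]. Coupling a high-order bound with low-order decay is in the spirit of [8], and time derivatives are combined with Stokes regularity as in [14]. Parametrization by level curves appears in [15, 3], and norms involving $\partial_1^{-1}$ appear in [6]. The new ingredients are the scales (2.4) and the estimates in Propositions 4.3 and 4.4.

### 1.4. Organization of the paper

Section 2 introduces the vector fields. Section 3 proves Theorem 1.1. Section 4 proves Theorem 1.2 and Corollary 1.3.

### 1.5. Notations

We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $\nabla^\perp=(-\partial_2,\partial_1)$. The proof uses parameters $\delta\in(0,1)$, $k\in\mathbb N$ and $\tau_0\ge1$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $t$, $\epsilon$ and $\tau_0$. Constants $C_*$ may depend on $\tau_0$.

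## 2. Preliminaries

### 2.1. The stream function

Let $\mathcal H$ consist of all $\Phi\in H^2(\Omega)$ such that $\nabla\Phi=0$ on $\partial\Omega$ and $\Phi=0$ on the outer boundary component. Extending $\Phi$ by constants gives a compactly supported function in $H^2(\mathbb R^2)$. Hence
$$
\|\Phi\|_{L^2_{x_2}L^\infty_{x_1}}\lesssim\|\partial_1\Phi\|,\qquad \|\nabla\Phi\|^2\lesssim\|\partial_1\Phi\|\|\Delta\Phi\|,\qquad\|\Phi\|_{H^2}\lesssim\|\Delta\Phi\|. \tag{2.1}
$$
In particular, $\|\partial_1\Phi\|$ controls $\|\Phi\|$ and the boundary values of $\Phi$.

Write $\theta=\rho-\rho_s$ and $u=\nabla^\perp\psi$ with $\psi\in\mathcal H$. Then
$$
\theta_t+u\cdot\nabla\theta=N^2\partial_1\psi, \tag{2.2}
$$
$$
\int \big(\nabla\psi_t\cdot\nabla\Phi+\Delta\psi\,\Delta\Phi+\theta\,\partial_1\Phi\big)=\int G\Phi\quad(\Phi\in\mathcal H),\qquad G:=u\cdot\nabla\Delta\psi. \tag{2.3}
$$
Thus $\Delta^2\psi=\Delta\psi_t+\partial_1\theta+G$. The function $G$ is a linear combination of second derivatives of $u\otimes u$. In all our results, $\theta=0$ on $\partial\Omega$ for all time.

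### 2.2. Two length scales

Fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance to $\partial\Omega$ near the boundary. Put
$$
\tau=\tau_0+t,\quad h=\tau^{-1/4},\quad \alpha=\partial_1d,\quad \ell=d+\frac{h^2}{h+d+\alpha^2},\quad m=h\sqrt\ell. \tag{2.4}
$$
Then $h^2\lesssim m\lesssim\min(h,\ell)$, $\ell\lesssim1$ and $\partial_tm\le0$.

We use three vector fields tangent to $\partial\Omega$:
$$
Z_0=d\,\partial_1,\qquad Z_1=\nabla^\perp d\cdot\nabla,\qquad Z_2=d\,\partial_2 .
$$
The field $Z_0$ is special because $[Z_0,\partial_1]=-\alpha\partial_1$. Below, $Z^\beta$ denotes any ordered product of $p$ such fields, of which $p'$ differ from $Z_0$.

**Lemma 2.1.** *We have $|\tau\partial_tm|\lesssim m$ and $h^{p'}m^i|\nabla^iZ^\beta m|\le C_{i,\beta}\,m$. Moreover,*
$$
\ell\partial_1=c_0Z_0+c_1hZ_1+c_2\cdot m\nabla
$$
*with uniformly bounded coefficients.*

*Proof.* The time derivative bound is immediate. Call $w>0$ a weight if $h^{p'}m^i|\nabla^iZ^\beta w|\lesssim w$ for all $i,\beta$. Products and real powers of weights are weights.

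Apply a nontrivial operator of this form to $\varrho=h+d+\alpha^2$. The result is $O(d)$ if the operator contains only $Z_0$, and $O(h)$ otherwise. Thus $\varrho$ and $\ell_0=h^2/\varrho$ are weights. The same operators applied to $d$ give $O(d)$ if $i=0$, and $O(m)$ if $i\ge1$. Hence $\ell=d+\ell_0$ and $m$ are weights.

Finally,
$$
\partial_1=(1-|\nabla d|^2)\partial_1-(\partial_2d)Z_1+\alpha\nabla d\cdot\nabla .
$$
Multiply by $\ell_0$, and use $1-|\nabla d|^2=O(d)$, $\ell_0\le h$ and $\ell_0|\alpha|\le h\sqrt{\ell_0}\le m$. ∎

### 2.3. Weighted derivatives

Set $\kappa=\tau^{-\delta}$ and $r=\kappa^3m$. A *word* is an operator
$$
\Gamma=(\kappa\tau)^a\,\kappa^{2p}h^{p'}\,r^i\,\partial_x^\iota Z^\beta\partial_t^a,\qquad |\iota|=i,
$$
and its order is $|\Gamma|=a+p+i$. It is *tangential* if $i=0$, *transversal* if $i\ge1$, and *spatial* if $a=0$. The powers of $\kappa$ are there to make commutators small. Define
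$$
\langle q\rangle_j=\sum_{|\Gamma|\le j}|\Gamma q|,\qquad |q|_j^2=\sum_{|\Gamma|\le j}\|\Gamma q\|^2,
$$
and let $|q|_j^{\rm sp}$ be the corresponding norm with spatial words only.

Words obey the Leibniz rule. We have $[\partial_t,\Gamma]=\tau^{-1}w_\Gamma\Gamma$, where $w_\Gamma$ is bounded, and $w_\Gamma\le-2\delta|\Gamma|$ for spatial words. Tangential words preserve $\mathcal H\cap C^\infty$ and preserve vanishing on $\partial\Omega$. If also $p\ge1$, they map $\mathcal H\cap C^\infty$ into $H_0^2$.

For tangential $\Gamma$, induction on $p$ gives
$$
[\Gamma,\nabla]=\kappa^2\sum c\,\nabla\Gamma',\qquad[\Gamma,\partial_1]=\kappa^2\sum L\Gamma',\qquad L=c\,\partial_1+h\,c'\cdot\nabla. \tag{2.5}
$$
Here the $\Gamma'$ are tangential words of lower order, and the coefficients are uniformly bounded with all their $x$-derivatives. By Lemma 2.1 and $\ell h\lesssim m$, every word satisfies
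$$
\begin{aligned}
\ell|\partial_1\Gamma q|+m|\nabla\Gamma q|&\lesssim\kappa^{-3}\langle q\rangle_{|\Gamma|+1},\\
\ell|[\Gamma,\partial_1]q|+m|[\Gamma,\nabla]q|&\lesssim\kappa^{-3}\langle q\rangle_{|\Gamma|}.
\end{aligned}\tag{2.6}
$$
By (2.5) and Poincaré's inequality, $|\nabla^2\psi|_j$ is comparable to the sum of $\|r^i\nabla^{i+2}\Gamma\psi\|$ over tangential $\Gamma$ with $i+|\Gamma|\le j$.

For $\Phi\in\mathcal H$, put
$$
\|\Phi\|_\tau=\tau\|\partial_1\Phi\|+\tau^{3/4}\|\nabla\Phi\|+\tau^{1/2}\|\Delta\Phi\|.
$$
By (2.1), the middle term is controlled by the other two. Also $\|L\Phi\|+\|L^*\Phi\|\lesssim\tau^{-1}\|\Phi\|_\tau$, where $L^*$ is the formal adjoint. Induction using (2.5) therefore yields, for tangential $\Gamma$,
$$
\|\Gamma\psi\|_\tau\lesssim\tau|\partial_1\psi|_{|\Gamma|}+\tau^{1/2}|\nabla^2\psi|_{|\Gamma|}. \tag{2.7}
$$

**Lemma 2.2.** *For smooth $q$, smooth $\Phi\in\mathcal H$, $n\ge2$ and $\nu>0$,*
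$$
\|q\|_{L^\infty_{x_2}L^2_{x_1}}^2\lesssim\|q\|\|q\|_{H^1},\qquad \|q\|_{L^\infty}^2\lesssim h^{-1}\!\!\sum_{q'\in\{q,Z_0q,hZ_1q\}}\!\!\|q'\|\|q'\|_{H^1}, \tag{2.8}
$$
$$
\|r\nabla q\|^2\lesssim\kappa^6\|q\|^2+\|q\|\|r^2\nabla^2q\|,\qquad |q|^{\rm sp}_{k-1}\le\nu|q|^{\rm sp}_k+C_\nu\|q\|, \tag{2.9}
$$
$$
\sum_{i\le n}\|r^i\nabla^{i+2}\Phi\|\lesssim\|\Delta\Phi\|+\sum_{j\le n-2}\|r^{j+2}\nabla^j\Delta^2\Phi\|. \tag{2.10}
$$

*Proof.* The first inequality follows by extension to $\mathbb R^2$ and the one-dimensional Sobolev inequality. Near $\partial\Omega$ it also holds with the level curves of $d$ in place of horizontal lines. On each such curve,
$$
\|q\|_{L^\infty}^2\lesssim h^{-1}\big(\|q\|_{L^2}^2+\|hZ_1q\|_{L^2}^2\big).
$$
In the interior we use horizontal lines and $Z_0$. This proves (2.8).

Since $|\nabla m|\lesssim1$, we can cover $\Omega$, with bounded overlap, by discs of radius comparable to $m$ on which $m$ is comparable to a constant. We may take the discs meeting $\partial\Omega$ to be centered on it. The same holds for $r$.

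Rescaling the standard interpolation inequality on the discs of radius $m$ gives the first part of (2.9). For a tangent field $V$, we also have $\|Vq\|^2=-\int q(V+\operatorname{div}V)Vq$. Applying these two arguments to the outermost derivative of a word gives
$$
(|q|_j^{\rm sp})^2\lesssim|q|_{j-1}^{\rm sp}|q|_{j+1}^{\rm sp},
$$
which implies the second part.

For (2.10), apply the local elliptic estimates for the clamped bilaplacian on the discs of radius $r$. Subtract an affine function on interior discs, and the boundary value on boundary discs. Poincaré's inequality then bounds the lower-order term by $\|\nabla^2\Phi\|_{L^2}$ on the enlarged disc. Sum over the discs. ∎

## 3. Long-time instability caused by the walls

*Proof of Theorem 1.1.* The identity
$$
\frac d{dt}\Big(\int\rho x_2+\frac12\|u\|^2\Big)=-\|\nabla u\|^2
$$
shows that $u\in L^\infty_tL^2\cap L^2_tH_0^1$ on $[0,\infty)$. Test the momentum equation with $\nabla^\perp\Phi$, where $\Phi\in H_0^2$, and integrate over $[t,t+1]$. Using $\|\rho_t\|_{H^{-1}}\le\|\rho_0\|_{L^\infty}\|u\|$ and $\|u\|_{L^4}^2\lesssim\|u\|\|\nabla u\|$, we obtain
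$$
\|\partial_1\rho(t)\|_{H^{-2}}\le C\Big(\|u(t)\|+\|u(t+1)\|+\int_t^{t+1}\|\nabla u\|\,ds\Big),
$$
with $C$ depending on the data. The right side is square integrable in time. Hence there are $t_n\to\infty$ with
$$
t_n\|\partial_1\rho(t_n)\|_{H^{-2}}^2\to0. \tag{3.1}
$$

If $\|\nabla\rho\|_{L^\infty}$ stays bounded, a subsequence of $\rho(t_n)$ converges uniformly. Its limit $\rho_\infty$ satisfies
$$
\partial_1\rho_\infty=0,\qquad\rho_\infty=\rho_0\text{ on }\partial\Omega,\qquad\rho_\infty\text{ is equimeasurable with }\rho_0. \tag{3.2}
$$
Every horizontal chord of $\Omega$ ends on $\partial\Omega$, so $\rho_\infty=\rho_s$. This proves the first assertion.

For the second, note that $\int\theta_0=\int\theta=-\int x_1\partial_1\rho$. Splitting $x_1$ with a cutoff at a small distance $s$ from the boundary gives
$$
\Big|\int\theta_0\Big|\lesssim s^{-3/2}\|\partial_1\rho\|_{H^{-2}}+s^{1/2}\|\partial_1\rho\|.
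$$
At time $t_n$, take $s$ to be a large fixed multiple of $\|\partial_1\rho\|_{H^{-2}}^{2/3}$. Then $\|\partial_1\rho(t_n)\|\ge c\|\partial_1\rho(t_n)\|_{H^{-2}}^{-1/3}$, and (3.1) finishes the proof. ∎

## 4. Asymptotic stability of stable stratifications

We write $A\preceq A'$ if $A\le C_*\kappa^{-C}A'$, where $C$ is an absolute constant, independent of $\delta$ and $k$. Only finitely many such exponents occur below. Fix $\delta$ so that all of them satisfy
$$
C\delta<\min(\sigma,1/32).
$$
Then fix $k\ge\max(8,1/\delta)$ and $K=2k+4$. The parameter $\tau_0$ is chosen in Proposition 4.3.

For $T\ge0$, define
$$
\mathcal E=|\theta|_k^2+\tau|\nabla^2\psi|_k^2+\kappa^2\tau^2|\partial_1\psi|_{k-1}^2,\qquad \mathcal M^2=\epsilon^2+\int_0^T\tau\mathcal E\,dt.
$$
The initial time derivatives are computed recursively from (1.1). Since the Leray projection is bounded on Sobolev spaces, $\mathcal E(0)\le C_*\epsilon^2$.

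We work on $[0,T]$ and assume that $\mathcal M\le\mathcal M_0$, where $\mathcal M_0\le 1$ is small depending on $\tau_0$.

### 4.1. Pointwise and nonlinear estimates

**Lemma 4.1.** *On $[0,T]$,*
$$
\tau|\theta|_{k-2}+\tau^{3/2}|\nabla^2\psi|_{k-2}+\tau^2|\partial_1\psi|_{k-2}+\tau^{7/4}\|u\|\preceq\mathcal M, \tag{4.1}
$$
$$
\tau^{5/8}\langle\theta\rangle_{k-4}+\tau^{9/8}\langle\nabla^2\psi\rangle_{k-4}+\tau^{13/8}\langle\partial_1\psi\rangle_{k-4}+\tau^{3/2}|u|\preceq\mathcal M\quad\text{in }\Omega. \tag{4.2}
$$

*Proof.* We have $\tau\|\partial_t\Gamma q\|\lesssim\kappa^{-1}|q|_{|\Gamma|+1}$. Thus the time derivatives of $\tau^2|\theta|_{k-2}^2$, $\tau^3|\nabla^2\psi|_{k-2}^2$ and $\tau^4|\partial_1\psi|_{k-2}^2$ are $O(\kappa^{-3}\tau\mathcal E)$. Integration proves the first three bounds in (4.1).

By (2.7), $\|\nabla\Gamma\psi\|\preceq\mathcal M\tau^{-7/4}$ for tangential words of order at most one. This gives the last bound in (4.1). Together with (2.8), it also gives $\|u\|_{L^\infty}^2\preceq\mathcal M^2\tau^{1/4-7/4-3/2}$.

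The remaining bounds follow from (2.8), Lemma 2.1 and $m\gtrsim\tau^{-1/2}$, which imply $\|\Gamma q\|_{L^\infty}\preceq\tau^{3/8}|q|_{|\Gamma|+2}$. ∎

In particular, $\|\nabla\theta\|_{L^\infty}\preceq\mathcal M\tau^{-1/8}$. Consequently $B:=-\partial_2\rho=N^2-\partial_2\theta$ satisfies
$$
B\approx1,\qquad|(\partial_t+u\cdot\nabla)B|=|\partial_2u\cdot\nabla\rho|\le C_*\mathcal M\tau^{-1}. \tag{4.3}
$$

**Lemma 4.2.** *For $|\Gamma|\le k$, define $R_\Gamma$ by*
$$
\Gamma(u\cdot\nabla\theta)=u\cdot\nabla\Gamma\theta+\partial_2\theta\,\Gamma\partial_1\psi+R_\Gamma.
$$
*Then*
$$
\|R_\Gamma\|+|u\cdot\nabla\theta|_{k-1}\le C_*\mathcal M\tau^{-1}\mathcal E^{1/2},
$$
$$
|u\otimes u|_k+\|r^2\langle G\rangle_{k-1}\|\le C_*\mathcal M\tau^{-1/2}\mathcal E^{1/2}.
$$

*Proof.* For $b=2,\infty$,
$$
\|\Gamma u/\ell\|_{L^b}\lesssim\|\langle\nabla^2\psi\rangle_{|\Gamma|}\|_{L^b}.
$$
For tangential words this is Hardy's inequality, because $\Gamma u=0$ on $\partial\Omega$. For transversal words it follows from $r\lesssim\ell$. Hence the functions
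$$
A_i=\ell^{-1}\langle u\rangle_i+m^{-1}\langle\partial_1\psi\rangle_{\min(i,k-1)}
$$
satisfy
$$
\|A_{k-4}\|_{L^\infty}\preceq\mathcal M\tau^{-9/8},\qquad\|A_k\|\preceq\tau^{-1/2}\mathcal E^{1/2}.
$$

Expand $u\cdot\nabla\theta=u_1\partial_1\theta+\partial_1\psi\,\partial_2\theta$ by the Leibniz rule and use (2.6). Each term of $R_\Gamma$, and of $\langle u\cdot\nabla\theta\rangle_{k-1}$, is bounded by $C\kappa^{-3}A_i\langle\theta\rangle_j$ with $i,j\le k$ and $i+j\le k+1$. The only term with $k$ derivatives on $\partial_1\psi$ has been removed in the definition of $R_\Gamma$.

If $i\le k-4$, estimate $A_i$ in $L^\infty$. Otherwise $j\le4$, and we estimate $\langle\theta\rangle_j$ in $L^\infty$. In both cases the $L^2$ norm is $\preceq\mathcal M\tau^{-9/8}\mathcal E^{1/2}$.

The terms in the second estimate are bounded by $\langle u\rangle_i\langle u\rangle_j$ or $\langle u\rangle_i\langle\nabla^2\psi\rangle_j$, with $i+j\le k$. Estimate the factor of lower order in $L^\infty$. ∎

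### 4.2. High-order estimates

The next proposition reduces the whole energy to the $L^2$ norm of $\theta$.

**Proposition 4.3.** *If $\tau_0$ is sufficiently large and then $\mathcal M_0$ is sufficiently small,*
$$
\tau^2\big(\|\theta\|^2+\|u\|^2\big)\big|_{t=T}+\int_0^T\tau\mathcal E\,dt\le C_*\Big(\epsilon^2+\int_0^T\tau\|\theta\|^2dt\Big).
$$

*Proof.* Put $\mu=\tau_0^{-\delta}+C_*\mathcal M\le1$. Unless stated otherwise, words have order at most $k$. For functions of $x$, the notation $O(\cdot)$ refers to the $L^2$ norm. By (2.7),
$$
\|\Gamma\psi\|_\tau\lesssim\kappa^{-1}\mathcal E^{1/2}\qquad(\Gamma\text{ tangential},\ |\Gamma|\le k-1). \tag{4.4}
$$

**Step 1: the velocity.** Equation (2.2) and Lemma 4.2 give
$$
\kappa\tau|\partial_1\psi|_{k-1}\lesssim|\theta|_k+\mu\mathcal E^{1/2}. \tag{4.5}
$$

Next, for tangential $\Gamma$ with $|\Gamma|\le k-1$, apply (2.10) to $\Gamma\psi$ with $n=\max(2,k-|\Gamma|)$. We have
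$$
\Delta^2\Gamma\psi=\Gamma(\partial_1\theta+\Delta\psi_t+G)+[\Delta^2,\Gamma]\psi.
$$
Since $r^2=\kappa^6h^2\ell$, estimate (2.6) bounds the contribution of $\partial_1\theta$ by $C\kappa^3\tau^{-1/2}|\theta|_k$. The time derivative and the commutator contribute at most $C\kappa^2|\nabla^2\psi|_k$. Lemma 4.2 handles $G$. Thus
$$
\tau|\nabla^2\psi|_k^2\lesssim\tau\sum_{\Gamma\text{ tangential}}\|\Delta\Gamma\psi\|^2+\mu\mathcal E. \tag{4.6}
$$

**Step 2: transversal derivatives of $\partial_1\psi$.** We claim that
$$
\|\Gamma\partial_1\psi\|+\|\Gamma(N^2\partial_1\psi)\|\lesssim\kappa\tau^{-1}\mathcal E^{1/2}\qquad(\Gamma\text{ transversal}). \tag{4.7}
$$
First let $\Gamma=r^i\partial_x^\iota\Gamma_0$, with $\Gamma_0$ tangential and $i\ge2$. Here we allow $|\Gamma|\le k+1$. Commute $\partial_1$ through $\Gamma_0$ using (2.5). The leading terms have the form
$$
r^i\nabla^i\partial_1\Gamma'\psi=\kappa^6h^2\,\ell\, r^{i-2}\partial_1\nabla^{i}\Gamma'\psi,\qquad|\Gamma'|\le|\Gamma_0|.
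$$
By Lemma 2.1, their norms are at most $C\kappa^3h^2|\nabla^2\psi|_k$. Every other term carries a factor $hr$ or $r^2$ and obeys the same bound. Hence
$$
\|\Gamma\partial_1\psi\|\lesssim\kappa^3\tau^{-1}\mathcal E^{1/2}\qquad(i\ge2).
$$

For $i=1$, apply the first inequality in (2.9) to $q=\Gamma_0\partial_1\psi$. Use the bound just proved and $\|q\|\le(\kappa\tau)^{-1}\mathcal E^{1/2}$. This proves the first part of (4.7).

In $\Gamma(N^2\partial_1\psi)$, the only additional terms are tangential derivatives of $\partial_1\psi$ of order at most $k-1$, with coefficients $O(r)$. They satisfy (4.7) as well.

**Step 3: the differentiated equations.** Apply $\Gamma$ to (2.2). Lemma 4.2, (2.5), (4.4) and (4.7) give
$$
(\partial_t+u\cdot\nabla)\Gamma\theta=\frac{w_\Gamma}{\tau}\Gamma\theta+\mathbf 1_\Gamma B\,\partial_1\Gamma\psi+O(\mu\tau^{-1}\mathcal E^{1/2}), \tag{4.8}
$$
where $\mathbf 1_\Gamma$ is one for tangential words and zero otherwise.

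If $\Gamma$ contains a time derivative, write $\Gamma=\kappa\tau\Gamma^\flat\partial_t$. For tangential $\Gamma$, we claim that
$$
\int\big(\nabla\partial_t\Gamma\psi\cdot\nabla\Phi+\Delta\Gamma\psi\,\Delta\Phi+\Gamma\theta\,\partial_1\Phi\big)=O(\mu\tau^{-1}\mathcal E) \tag{4.9}
$$
for $\Phi=\Gamma\psi$, and also for $\Phi=\Gamma^\flat\psi$ when it is defined.

If $p=0$, differentiate (2.3) in time. If $p\ge1$, apply $\Gamma$ to the strong form and use $\Phi\in H_0^2$. In either case $\|\Delta\Phi\|\lesssim\tau^{-1/2}\mathcal E^{1/2}$. The commutator with $\Delta^2$ contributes $O(\kappa^2\tau^{-1}\mathcal E)$. The commutator with $\Delta\partial_t$ contributes $O(\tau^{-2}\mathcal E)$. The term $G$ is handled by two integrations by parts and Lemma 4.2.

It remains to bound the terms $\kappa^2\int(L\Gamma'\theta)\Phi$ arising from $[\Gamma,\partial_1]$. These occur only when $p\ge1$.

For $\Phi=\Gamma^\flat\psi$, integrate by parts and use (4.4). For $\Phi=\Gamma\psi$, write $\Gamma=V\Gamma''$, where $V$ is $\kappa^2Z_0$, $\kappa^2hZ_1$ or $\kappa^2hZ_2$. We have
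$$
(V+\operatorname{div}V)L=LV+L',
$$
with $L'$ of the same form as $L$. Tangential derivatives of $\theta$ vanish on $\partial\Omega$, so two integrations by parts give
$$
\kappa^2\Big|\int(L\Gamma'\theta)V\Gamma''\psi\Big|\lesssim\kappa^2|\theta|_k\,\tau^{-1}\|\Gamma''\psi\|_\tau\lesssim\kappa\tau^{-1}\mathcal E.
$$
This proves (4.9).

**Step 4: words containing a time derivative.** Define
$$
e_\Gamma=\int B^{-1}|\Gamma\theta|^2+\mathbf 1_\Gamma\|\nabla\Gamma\psi\|^2,\qquad\mathcal B=\sum_\Gamma\tau^2e_\Gamma\big|_{t=T}.
$$
Suppose $\Gamma=\kappa\tau\Gamma^\flat\partial_t$. By (2.2),
$$
\Gamma\theta=\kappa\tau\Gamma^\flat(N^2\partial_1\psi-u\cdot\nabla\theta).
$$
If $\Gamma$ is transversal, (4.7) and Lemma 4.2 give $\|\Gamma\theta\|\lesssim\mu\mathcal E^{1/2}$.

If $\Gamma$ is tangential, then $\Gamma\theta=\kappa\tau N^2\partial_1\Gamma^\flat\psi+O(\mu\mathcal E^{1/2})$. Multiply by $N^{-2}\Gamma\theta$, integrate, and use (4.9) with $\Phi=\Gamma^\flat\psi$. Since $\kappa\tau\partial_t\Gamma^\flat\psi=\Gamma\psi+\kappa w_{\Gamma^\flat}\Gamma^\flat\psi$, we obtain
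$$
\|\Gamma\theta/N\|^2=-\kappa\tau\frac d{dt}\int\nabla\Gamma\psi\cdot\nabla\Gamma^\flat\psi+O(\mu\mathcal E).
$$
Multiplication by $\tau$ and integration by parts in time now yield
$$
\sum_{\Gamma\text{ not spatial}}\int_0^T\tau\|\Gamma\theta\|^2dt\lesssim C_*\epsilon^2+\mu\mathcal B+\mu\int_0^T\tau\mathcal E\,dt. \tag{4.10}
$$

**Step 5: summation.** Multiply (4.8) by $B^{-1}\Gamma\theta$ and integrate. For tangential words, add (4.9) with $\Phi=\Gamma\psi$. The coupling terms cancel, and (4.3) gives
$$
\frac12\frac d{dt}(\tau^2e_\Gamma)+\mathbf 1_\Gamma\tau^2\|\Delta\Gamma\psi\|^2\le\tau\int(1+w_\Gamma)B^{-1}|\Gamma\theta|^2+C\mu\tau\mathcal E.
$$
For spatial words of order $k$, we have $1+w_\Gamma\le1-2\delta k\le-1$. The spatial words of lower order are controlled by the second inequality in (2.9). The other words are controlled by (4.10).

Sum over $\Gamma$, integrate in time, and use (4.5) and (4.6). The result is
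$$
\mathcal B+\int_0^T\tau\mathcal E\,dt\lesssim C_*\epsilon^2+\int_0^T\tau\|\theta\|^2dt+\mu\Big(\mathcal B+\int_0^T\tau\mathcal E\,dt\Big).
$$
The implicit constant is independent of $\tau_0$. Choosing $\tau_0$ large and then $\mathcal M_0$ small absorbs the last term. ∎

### 4.3. Decay through a displacement potential

On each vertical chord of $\Omega$, the functions $\rho$ and $\rho_s$ are strictly decreasing and have the same endpoint values. Hence there is a smooth function $\eta$, vanishing on $\partial\Omega$, such that
$$
\rho(t,x_1,x_2+\eta(t,x))=\rho_s(x_2).
$$
Set $H_s(x)=(x_1,x_2+s\eta)$ for $0\le s\le1$, and $H=H_1$. These maps are uniformly bi-Lipschitz diffeomorphisms of $\overline\Omega$. The transport equation gives
$$
\eta_t=(u_2-u_1\partial_1\eta)\circ H=\partial_1(\psi\circ H),
$$
where only the velocity is composed with $H$.

At time zero, write $x=Y(a)$ and use $(x_1,a_2)$ as coordinates on $\overline\Omega$. The form
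$$
(x_2-a_2)\,dx_1+(a_1-x_1)\,da_2
$$
is closed because $Y$ preserves area. It vanishes on $\partial\Omega$, so it is exact. Its primitive $\zeta_0\in\mathcal H$ satisfies $\partial_1\zeta_0=\eta(0)$ and $\|\zeta_0\|_{C^4}\lesssim\epsilon$.

Define $\zeta=\zeta_0+\int_0^t\psi\circ H\,dt'$. Then $\zeta\in\mathcal H$ and
$$
\partial_1\zeta=\eta,\qquad\zeta_t=\psi+Q,\qquad Q:=\psi\circ H-\psi\in H_0^2. \tag{4.11}
$$
Since $\theta=\eta\int_0^1B\circ H_s\,ds$, we also have $|\theta|\approx|\eta|$. The remainder $P:=\theta-N^2\eta$ satisfies
$$
\|P\|\lesssim(\|\nabla\theta\|_{L^\infty}+\|\eta\|_{L^\infty})\|\eta\|\preceq\mathcal M^2\tau^{-9/8}. \tag{4.12}
$$

Let $\|\cdot\|_*$ be the Hilbert norm on linear functionals that is dual to the norm $\|N\partial_1\Phi\|$ on $\mathcal H$. We collect the nonlinear terms in
$$
\mathcal L(\Phi)=\int\big(\Delta Q\,\Delta\Phi+G\Phi-P\,\partial_1\Phi\big).
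$$
The key point is that $\|\mathcal L\|_*$ is integrable in time, whatever the shape of the boundary.

**Proposition 4.4.** *We have $\|\mathcal L\|_*\preceq\mathcal M^2\tau^{-17/16}$ and $\|\nabla Q\|\preceq\mathcal M^2\tau^{-15/8}$.*

*Proof.* Write $q^\sharp=\sum_{i\le4}m^i|\nabla^iq|$. By (4.2), $\theta^\sharp/m\preceq\mathcal M\tau^{-1/8}$, which is small. In particular, $m\circ H_s\approx m$ and $\ell\circ H_s\approx\ell$.

We have $\eta=\vartheta\circ H$, where $\vartheta=x_2-\rho_s^{-1}(\rho)$ satisfies $\vartheta^\sharp\lesssim\theta^\sharp$. Differentiating this identity and solving successively for the derivatives of $\eta$ gives $\eta^\sharp\lesssim\theta^\sharp\circ H$. Therefore
$$
\|\eta^\sharp\|\preceq\mathcal M\tau^{-1},\qquad\eta^\sharp/m\preceq\mathcal M\tau^{-1/8}. \tag{4.13}
$$
It follows that
$$
\|\nabla Q\|\lesssim\|\eta\|_{L^\infty}\|\nabla^2\psi\|+\|\nabla\eta\|_{L^\infty}\|u\|\preceq\mathcal M^2\tau^{-15/8}.
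$$

The terms $P$ and $G$ in $\mathcal L$ are controlled by (4.12) and by $\|G\|\le\|u\|_{L^\infty}\|\nabla\Delta\psi\|\preceq\mathcal M^2\tau^{-5/2}$.

For the remaining term, subtract from $\Phi$ its boundary values multiplied by fixed cutoffs that are constant near $\partial\Omega$. By (2.1) and $Q\in H_0^2$, the subtracted part contributes $O(\|Q\|\|\partial_1\Phi\|)$. So it suffices to estimate $\int\Phi\,\Delta^2Q$ for $\Phi\in H_0^2$.

Apply the chain rule, and the fundamental theorem of calculus to $(\nabla^4\psi)\circ H-\nabla^4\psi$. This writes $\nabla^4Q$ as a sum of averages in $s$, possibly concentrated at $s=1$, of terms
$$
(\nabla^j\psi)\circ H_s\prod_{l=1}^n\nabla^{k_l}\eta,\qquad n\ge1,\quad1\le j\le5,\quad 0\le k_l\le 4,\quad j+\sum_l(k_l-1)=4.
$$
By (4.13), each such term is bounded by a constant times $\eta^\sharp\,(W\circ H_s)$, where
$$
W=m^{-3}g+m^{-4}|u|,\qquad g=\sum_{i\le3}m^i|\nabla^{i+2}\psi|.
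$$
We split $\Omega$ into two regions, using a small constant $c_0\le1/4$ that depends only on $\Omega$.

**The region $\ell>c_0h$.** Here $m\gtrsim\tau^{-3/8}$. By (4.1), $\|g\|\preceq\mathcal M\tau^{-3/2}$ and $\|g\|_{H^1}\preceq\mathcal M\tau^{-1}$. The first inequality in (2.8) gives
$$
\|g\circ H_s\|_{L^\infty_{x_2}L^2_{x_1}}\preceq\mathcal M\tau^{-5/4},\qquad\|u\circ H_s\|_{L^\infty_{x_2}L^2_{x_1}}\preceq\mathcal M\tau^{-13/8}.
$$
Hölder's inequality and (2.1) now yield
$$
\begin{aligned}
\int_{\{\ell>c_0h\}}|\Phi|\,\eta^\sharp\,(W\circ H_s)
&\preceq\|\partial_1\Phi\|\,\mathcal M^2\tau^{-1}\big(\tau^{9/8-5/4}+\tau^{3/2-13/8}\big)\\
&\preceq\mathcal M^2\tau^{-9/8}\|\partial_1\Phi\|.
\end{aligned}
$$

**The region $\ell\le c_0h$.** By (2.4), here
$$
\alpha^2\ge\frac h{2c_0},\qquad d\le2c_0^2\alpha^2,\qquad|\alpha|\sqrt\ell\gtrsim h.
$$
Move horizontally from such a point in the direction in which $d$ decreases. After a distance $b$, as long as we remain in $\Omega$, the value of $d$ is at most $d-|\alpha|b+Cb^2$. For small $c_0$, this is negative at $b=2d/|\alpha|$. Thus the horizontal distance to $\partial\Omega$ is at most $2d/|\alpha|$. Hardy's inequality on horizontal chords gives
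$$
\|\alpha\Phi/d\|_{L^2(\{\ell\le c_0h\})}\lesssim\|\partial_1\Phi\|.
$$

By (4.2) and the no-slip condition, everywhere in $\Omega$,
$$
g\preceq\mathcal M\tau^{-9/8},\qquad|u|\lesssim\big(\ell\|\nabla u\|_{L^\infty}\|u\|_{L^\infty}\big)^{1/2}\preceq\mathcal M\sqrt\ell\,\tau^{-21/16}.
$$
Using $d\le\ell$ and $m=h\sqrt\ell$, we find in the present region that
$$
\frac d{|\alpha|}\,W\circ H_s\preceq\frac{\mathcal M}{|\alpha|\sqrt\ell}\big(h^{-3}\tau^{-9/8}+h^{-4}\tau^{-21/16}\big)\preceq\mathcal M\tau^{-1/16}.
$$
Together with (4.13), this bounds the integral over the region by $\mathcal M^2\tau^{-17/16}\|\partial_1\Phi\|$, in the sense of $\preceq$. ∎

**Proposition 4.5.** *We have $\displaystyle\int_0^T\tau\|\theta\|^2dt\le C_*(\epsilon^2+\mathcal M^3)$.*

*Proof.* Define the time-dependent functional
$$
\mathcal F(\Phi)=\int(\Delta\zeta\,\Delta\Phi+\nabla\psi\cdot\nabla\Phi).
$$
Integration by parts and (2.1) show that $\|\mathcal F|_{t=0}\|_*\lesssim\epsilon$. Equations (2.3) and (4.11) give
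$$
\mathcal F_t(\Phi)=-\int N^2\partial_1\zeta\,\partial_1\Phi+\mathcal L(\Phi). \tag{4.14}
$$
The first term on the right is minus the Riesz image of $\zeta$. Taking the $*$-inner product with $\mathcal F$, and using $\psi=\zeta_t-Q$, we obtain
$$
\frac12\frac d{dt}\big(\|\mathcal F\|_*^2+\|\nabla\zeta\|^2\big)+\|\Delta\zeta\|^2\le\|\mathcal F\|_*\|\mathcal L\|_*+\|\nabla\zeta\|\|\nabla Q\|.
$$
Proposition 4.4 and the choice of $\delta$ imply
$$
\int_0^T\|\Delta\zeta\|^2dt\le C_*(\epsilon+\mathcal M^2)^2. \tag{4.15}
$$

Next, take $\Phi=\zeta$ in (4.14):
$$
\frac d{dt}\Big(\frac12\|\Delta\zeta\|^2+\int\nabla\psi\cdot\nabla\zeta\Big)+\|N\eta\|^2=\|u\|^2+\int\nabla\psi\cdot\nabla Q+\mathcal L(\zeta).
$$
The basic energy identity for (2.2) and (2.3) is
$$
\frac12\frac d{dt}\big(\|u\|^2+\|\theta/N\|^2\big)+\|\Delta\psi\|^2=\frac12\int\theta^2u_2\,\partial_2(N^{-2}).
$$
Adding a large multiple of the second identity to the first produces an energy
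$$
J\approx\|\Delta\zeta\|^2+\|u\|^2+\|\theta\|^2.
$$
We have $|\mathcal L(\zeta)|\le\|\mathcal L\|_*\|N\eta\|\preceq\mathcal M^3\tau^{-33/16}$, and the other cubic terms decay faster. Hence
$$
J'+c\big(\|\theta\|^2+\|\Delta\psi\|^2\big)\le C_*\mathcal M^3\tau^{-2-1/32}. \tag{4.16}
$$
Integrating (4.16) and using (4.15) gives $\int_0^TJ\,dt\le C_*(\epsilon^2+\mathcal M^3)$. Now multiply (4.16) by $\tau$ and integrate again. ∎

### 4.4. Proof of Theorem 1.2

As long as $\mathcal M\le\mathcal M_0$, Propositions 4.3 and 4.5 give
$$
\mathcal M^2\le C_*(\epsilon^2+\mathcal M^3).
$$
The quantity $\mathcal M$ is continuous in $T$ and equals $\epsilon$ at $T=0$. Therefore $\mathcal M\le C_*\epsilon$ for all $T$, provided $\epsilon_0$ is small.

Proposition 4.3 now bounds the first two terms in (1.4). For the third, change variables by $H$ and integrate by parts in $x_2$:
$$
\int\theta x_2=\int N^2\Big(x_2\eta+\frac{\eta^2}2\Big)=\frac12\|N\eta\|^2.
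$$
The last equality uses $\eta=\partial_1\zeta$ with $\zeta\in\mathcal H$. This proves (1.4).

Lemma 4.1 gives the first two bounds in (1.5). In particular,
$$
\int_t^\infty\|u\|_{C^1}\,dt'\le C_*\epsilon(1+t)^{-1/8+\sigma}.
$$
Thus $X_t\circ Y$ converges in $C^1$, at this rate, to an area-preserving map $S$ that fixes $\partial\Omega$.

Passing to the limit in $\rho(t)\circ X_t\circ Y=\rho_s$ gives $\rho_s\circ S=\rho_s$, so $S_2=x_2$. Area preservation then gives $\partial_1S_1=1$. Every horizontal chord ends on $\partial\Omega$, so $S=\mathrm{id}$. ∎

### 4.5. Proof of Corollary 1.3

On $\partial\Omega$, the height $x_2$ has exactly two critical points, both nondegenerate. We use the following consequence of Whitney's theorem on even functions [17]. If $b\in C^\infty(\partial\Omega)$ takes equal values at points of equal height, then $b=c(x_2)$ for a smooth $c$ with $\|c\|_{C^n}\lesssim\|b\|_{C^{2n}}$.

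Suppose $\rho_0=\rho_0^*$ on $\partial\Omega$. Applying this fact to $\rho_0-\rho_s$ shows that $\rho_0^*$ is smooth and $O(\epsilon)$-close to $\rho_s$ in a high norm. In particular it satisfies (1.3), with $\gamma/2$ in place of $\gamma$.

Define $\eta_0$ by $\rho_0(x_1,x_2+\eta_0)=\rho_0^*(x_2)$. Then $\eta_0=0$ on $\partial\Omega$, and equimeasurability says that $\eta_0$ has zero integral on each horizontal chord. Extend $\eta_0$ smoothly to the plane, and let $\Xi$ be a primitive in $x_1$. The function $\Xi$ takes equal values at the two ends of each chord, so $\Xi=c(x_2)$ on $\partial\Omega$ for a smooth $c$.

Now $\zeta_0=\Xi-c(x_2)$ vanishes on $\partial\Omega$, and so does $\partial_1\zeta_0=\eta_0$. Hence $\nabla\zeta_0=0$ at all boundary points except possibly the two critical ones, and at those by continuity. For $K'$ large, $\|\zeta_0\|_{C^{K+1}}\lesssim\epsilon$. The formula
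$$
Y(x_1+\partial_2\zeta_0,\,x_2)=(x_1,\,x_2+\partial_1\zeta_0)
$$
defines a diffeomorphism fixing $\partial\Omega$. It preserves area, because the two maps of $x$ appearing here have the same Jacobian. Moreover $\rho_0\circ Y=\rho_0^*$, so Theorem 1.2 applies.

Conversely, suppose $\|\nabla\rho\|_{L^\infty}$ stays bounded. By (3.2) and convexity, some profile $\rho_\infty(x_2)$ equals $\rho_0$ on $\partial\Omega$ and is equimeasurable with it. By Whitney's theorem, $\rho_\infty$ is $C^1$-close to $\rho_s$, hence decreasing. Thus $\rho_\infty=\rho_0^*$, and we are in the first case. ∎
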